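\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
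\newcommand{\PP}{\mathbb P}
\newcommand{\bfA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\hO}{\widehat{\cO}}
\newcommand{\ol}{\overline}
\newcommand{\desc}{\mathrm{desc}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\orb}{\mathrm{orb}}

\begin{document}

\title[Descent on stacks is a complete obstruction]
{Descent on algebraic stacks is a complete obstruction to rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth projective variety over a totally real number field
is the coarse space of a smooth proper Deligne--Mumford stack, birational to it
and surjective on rational points, on which finite descent is the only
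obstruction to the Hasse principle. As the stack varies, its descent set cuts out
the closure of the rational points in the ad\`elic space. Through Weil restriction,
descent on stacks therefore accounts for every failure of the Hasse principle and
of weak approximation on smooth projective varieties over any number field.
The results are unconditional.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{intro}

Let $k$ be a number field with ad\`ele ring $\bfA_k$. We call a $k$-variety
\emph{nice} if it is smooth, projective and geometrically integral.

For a nice variety $X$, the descent set and the Brauer--Manin set bound the
closure of the rational points:
\[
\ol{X(k)}\subseteq X(\bfA_k)^{\desc}\subseteq X(\bfA_k)^{\Br}\subseteq X(\bfA_k).
\]
One would like an obstruction of this kind that is always sharp. The
Brauer--Manin obstruction is not, by Skorobogatov \cite{Sko99}, and neither is
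the descent obstruction, by Poonen \cite{Poo10} and Demarche \cite{Dem09}.
The natural unramified refinements do not help. The \'etale Brauer--Manin set
\cite{Dem09,Sko09}, the \'etale homotopy set \cite{HS13} and the iterated descent
set \cite{Cao20} all equal $X(\bfA_k)^{\desc}$.

Lv and Wu \cite{LW} developed the Brauer--Manin and descent obstructions on
algebraic stacks, and showed that several comparison theorems for varieties
persist there; see also \cite{Lv26,LWZ26}. Local-global principles for stacky curves
of small genus were studied by Bhargava and Poonen \cite{BP22} and by Santens
\cite{San22}. Stacks also offer a way to refine the obstructions of a
\emph{variety}. A branched Galois cover $Y\to X$ with group $G$ is a torsor over
the stack $[Y/G]$, and every rational point of $X$ lifts to this stack.
Schlank \cite{Sch09} used branched covers to explain instances of Poonen's
construction. Demeio \cite{Dem26}, following a question of Harari, studied the
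obstruction given by the local points on the twists of a branched cover.
The closest general result is due to Corwin and Schlank \cite{CS20}: over a totally
real or imaginary quadratic field, a variety without rational points is covered by
open subsets with empty Brauer--Manin sets. That result depends on removing
divisors and on integrality with respect to them.

We prove that nothing has to be removed, and that a finite amount of
ramification is always enough.
Section \ref{frame} recalls obstructions on stacks and defines the
\emph{orbifold models} $\pi:\cX=[Y/G]\to X$ of a nice variety. These are smooth
proper Deligne--Mumford stacks, isomorphic to $X$ over a dense open subset.
Section \ref{rm} constructs a complete family of abelian surfaces with real
multiplication, with prescribed local behaviour.
Section \ref{rat} shows that local points of this family which share a global
Galois representation are rational at the places of degenerate reduction.
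Section \ref{main} builds an orbifold model of an arbitrary nice variety from the
family and proves the main theorems.
Section \ref{cons} treats arbitrary number fields, quotient stacks and
decidability.

To state the results, let $\cX(\bfA_k)^{\fin}\supseteq\cX(\bfA_k)^{\desc}$ be the
set cut out by torsors under finite constant groups, and put
\begin{equation} \label{eq_orb}
X(\bfA_k)^{\orb}=\bigcap_{\text{all orbifold models }\pi:\cX\to X}
\ol{\pi\bigl(\cX(\bfA_k)^{\fin}\bigr)}.
\end{equation}

\begin{theorem}[Theorem \ref{thm_hasse}] \label{thm_A}
Let $X$ be a nice variety over a totally real number field $k$, and let $S$ be a
nonempty finite set of finite places. There is an orbifold model $\cX$ of $X$ such
that $\cX(\bfA_k)^{\fin}$ and $\cX(\bfA_k)^{\desc}$ both have image exactly $X(k)$
in $\prod_{v\in S}X(k_v)$. In particular,
\[
X(k)\neq\emptyset\iff\cX(\bfA_k)^{\desc}\neq\emptyset
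\iff\cX(\bfA_k)^{\fin}\neq\emptyset.
\]
\end{theorem}

\begin{theorem}[Theorem \ref{thm_weak} and Corollary \ref{cor_any}] \label{thm_B}
Let $X$ be a nice variety over a number field $k$. If $k$ is totally real, then
\[
\ol{X(k)}=X(\bfA_k)^{\orb}.
\]
For arbitrary $k$, one has $\ol{X(k)}=(\Res_{k/\QQ}X)(\bfA_\QQ)^{\orb}$.
\end{theorem}

The closures are taken in the full ad\`elic space, archimedean places included.
No hypothesis is made on the geometry of $X$, and no conjecture is used.
The variety $X$ may be simply connected, for example, in which case its own
finite descent obstruction is vacuous. The limits of the statements are
discussed in Remark \ref{rk_limits}.

The main tool is potential modularity. The passage from finite descent to Galois
representations, and from these to abelian varieties, is due to Helm and Voloch
\cite{HV11}. It was pursued for moduli of abelian varieties by Patrikis, Voloch
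and Zarhin \cite{PVZ16} under standard conjectures, and for Hilbert modular
varieties by Baldi and Grossi \cite{BG21}. Stix \cite{Sti15} and Steklov
\cite{Ste26} study the representations obtained from the Legendre family, where
the difficulty is that infinitely many primes may ramify. Complete families avoid
this difficulty; Alp\"oge \cite{Alp21} combined them with potential modularity to
obtain effective height bounds. Our use of a twisted Hilbert modular surface and
of Moret-Bailly's theorem follows Taylor \cite{Tay02}.

Modularity produces some point of a moduli space, but we need a point of $X$.
Two further steps supply it. First, we arrange degenerate reduction at the places
of $S$. There the local Galois representation determines the abelian surface up
to isogeny, and this forces the \emph{given} local points to be global. Second, we
embed $X$ in a space of polynomials in such a way that all its points over a given
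finite set of completions become totally split polynomials. This makes the number
fields produced by descent totally real, whatever $X$ is.

\section{Points, obstructions and orbifold models} \label{frame}

We write $\Gamma_K$ for the absolute Galois group of a field $K$, and $\fS_m$ for
the symmetric group. For a place $v$ of a number field $k$, an embedding
$\ol k\hookrightarrow\ol{k_v}$ identifies $\Gamma_v=\Gamma_{k_v}$ with a subgroup
of $\Gamma_k$.

\subsection{Points and obstructions}
We follow \cite[Sections 2 and 5]{LW}. For an algebraic $k$-stack $\cX$ and a
$k$-algebra $R$, let $\cX(R)$ be the set of isomorphism classes of morphisms
$\Spec R\to\cX$. A point $x\in\cX(\bfA_k)$ has components $x_v\in\cX(k_v)$.
It lies in $\cX(\bfA_k)^{\desc}$ if, for every linear $k$-group $G$ and every
$G$-torsor over $\cX$, the pullback of the torsor by $x$ comes from a $G$-torsor
over $k$. Asking this only for finite constant groups $G$ defines
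$\cX(\bfA_k)^{\fin}$. Both sets are functorial in $\cX$, and we have
\begin{equation} \label{eq_chain}
\cX(k)\to\cX(\bfA_k)^{\desc}\subseteq\cX(\bfA_k)^{\fin}.
\end{equation}

\subsection{Finite descent and local systems}
Let $\cO$ be the ring of integers of a number field and
$\hO=\varprojlim\cO/n\cO$. By a \emph{local system} we mean a projective system
$\cT=(\cT_n)_{n\ge1}$ of locally free \'etale sheaves of $\cO/n\cO$-modules of
rank two, whose transition maps identify $\cT_{nn'}/n$ with $\cT_n$. Over a
field $K$, this is a free $\hO$-module of rank two with a continuous linear action
of $\Gamma_K$. The next lemma is a form of the compactness argument of Harari and
Stix \cite{HS12}.

\begin{lemma} \label{lemm_global}
Let $\cC\to\cX$ be a representable finite \'etale morphism of constant degree $m$
between algebraic $k$-stacks, let $\cT$ be a local system on $\cC$, and let
$x\in\cX(\bfA_k)^{\fin}$. Then there are an \'etale $k$-algebra $L$ of degree $m$
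and a local system $T$ on $\Spec L$ such that
\[
(\Spec L,T)\times_k k_v\cong x_v^*(\cC,\cT)
\qquad\text{for every place $v$ of $k$.}
\]
\end{lemma}

\begin{proof}
Put $G_n=\GL_2(\cO/n\cO)^m\rtimes\fS_m$ and $G_\infty=\varprojlim G_n$.
A finite \'etale cover of degree $m$ carrying a locally free sheaf of
$\cO/n\cO$-modules of rank two is the same thing as a $G_n$-torsor.
A trivialization of $x_v^*(\cC,\cT)$ over $\ol{k_v}$ gives a continuous homomorphism
$r_v:\Gamma_v\to G_\infty$, with reductions $r_{v,n}:\Gamma_v\to G_n$.

Let $R_n$ be the set of continuous homomorphisms $\Gamma_k\to G_n$ whose
restriction to $\Gamma_v$ is conjugate to $r_{v,n}$ for every $v$. It is nonempty
because $x\in\cX(\bfA_k)^{\fin}$. The Galois extensions cut out by two elements of
$R_n$ have the same completely split places, so they coincide by Chebotarev's
theorem. Hence $R_n$ is finite, and $\varprojlim R_n$ contains an element
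$r:\Gamma_k\to G_\infty$.

For fixed $v$, the elements of $G_n$ conjugating the reduction of $r|_{\Gamma_v}$
to $r_{v,n}$ form a projective system of nonempty finite sets. Thus $r|_{\Gamma_v}$
is conjugate to $r_v$ in $G_\infty$. We take for $(L,T)$ the pair defined by $r$.
\end{proof}

\subsection{Orbifold models}

\begin{definition}
Let $X$ be a nice $k$-variety. An \emph{orbifold model} of $X$ is a stack
$\cX=[Y/G]$, where $G$ is a finite group acting on a smooth projective $k$-scheme
$Y$, together with an isomorphism $Y/G\cong X$ such that the action is free over a
dense open subset of $X$.
\end{definition}

The stack $\cX$ is smooth, proper and Deligne--Mumford. The morphism
$\pi:\cX\to X$ is its coarse space, and is an isomorphism wherever the action is
free. No rational points are lost in passing to $\cX$, by the following case of
the valuative criterion of \cite{BV24}.

\begin{lemma} \label{lemm_surj}
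For every field $K\supseteq k$, the map $\cX(K)\to X(K)$ is surjective.
\end{lemma}

\begin{proof}
Let $y\in X(K)$. As $X$ is smooth, there is a morphism $\Spec K[[t]]\to X$ with
closed point $y$ and with generic point in the locus where the action is free.
Pulling back $Y$ gives a $G$-torsor over $K((t))$. Since $K$ has characteristic
zero, this torsor becomes unramified over $K((s))$, where $s^{|G|}=t$. So it extends
to a $G$-torsor $Q$ over $K[[s]]$. The equivariant morphism from the generic fibre
of $Q$ to $Y$ extends to $Q$, because $Y$ is proper. Its closed fibre is a point of
$\cX(K)$ above $y$.
\end{proof}

\section{Abelian surfaces with real multiplication} \label{rm}

From now on, $F=\QQ(\sqrt5)$ and $\cO=\ZZ[\varepsilon]$, where
$\varepsilon=(1+\sqrt5)/2$. The ring $\cO$ is principal, its totally positive units
are squares, and its different has the totally positive generator
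$\varepsilon\sqrt5$.

An \emph{$\cO$-surface} is an abelian scheme of relative dimension two, over a base
of characteristic zero, with an action of $\cO$. Its torsion subgroups form a local
system $TA=(A[n])_n$. Over a field, we have the rational Tate modules
$V_rA=\bigoplus_{\lambda\mid r}V_\lambda A$, which are free of rank two over
$F_r=F\otimes\QQ_r=\prod_{\lambda\mid r}F_\lambda$. Polarizations are always
required to be $\cO$-linear. The Weil pairing shows that $\det V_\lambda A$ is the
cyclotomic character.

\subsection{Degenerate surfaces over local fields}
Let $K$ be a finite extension of $\QQ_p$. We call an $\cO$-surface over $K$
\emph{degenerate} if it does not have potentially good reduction. Part (ii) of the
next lemma is the analogue for real multiplication of Serre's isogeny theorem for
Tate curves \cite[Chapter IV, Appendix A.1]{Ser68}; see also \cite{Rib76}.

\begin{lemma} \label{lemm_tate}
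Let $A$ and $B$ be degenerate $\cO$-surfaces over $K$.
\begin{enumerate}[\upshape (i)]
\item For every prime $\lambda$ of $F$, the restriction of $V_\lambda A$ to any
sufficiently small open subgroup of $\Gamma_K$ is a nonsplit extension of
$F_\lambda$ by $F_\lambda(1)$. In particular $\End_{F_r[H]}(V_rA)=F_r$ for every
prime number $r$ and every open subgroup $H\subseteq\Gamma_K$. If $\lambda\nmid p$,
then inertia acts on $V_\lambda A$ through an infinite group.
\item If $V_pA\cong V_pB$ as $F_p[\Gamma_K]$-modules, then there is an $\cO$-linear
isogeny $A\to B$ over $\ol K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $K$ by a finite extension over which both surfaces are semistable
with split toric part. The rational character group of the toric part of the
reduction of $A$ is a nonzero $F$-vector space, so this torus has dimension two.
Thus $A^{\mathrm{an}}=D^{\mathrm{an}}/\Lambda$ for a split torus $D$ and a lattice
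$\Lambda\subset D(K)$, functorially in $A$ \cite{BL91}.

Both $\Lambda\otimes\QQ$ and $X_*(D)\otimes\QQ$ have dimension one over $F$.
After choosing bases, the inclusion
$\Lambda\subset D(K)=X_*(D)\otimes K^\times$ is described by an element
$q_A\in F\otimes_\ZZ K^\times$. The valuation of $K$ induces an $F$-linear map
$\ord:F\otimes K^\times\to F$, and $\ord(q_A)\neq0$ because $\Lambda$ is a lattice.
For every prime number $r$, the uniformization gives an exact sequence
\[
0\to F_r(1)\to V_rA\to F_r\to0.
\]
Its class in $H^1(K,F_r(1))=F\otimes_\QQ H^1(K,\QQ_r(1))$ is the image of $q_A$
under the Kummer map. The valuation extends to an $F_r$-linear map
$H^1(K,F_r(1))\to F_r$, which sends this class to $\ord(q_A)\in F^\times$.
So each $\lambda$-component of the sequence is nonsplit, and it remains so over
finite extensions of $K$. When $\lambda\nmid p$, the nonvanishing of the valuation
says that inertia acts by nontrivial unipotent matrices. A nonsplit extension of two
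distinct characters has only scalar endomorphisms. This proves (i).

An isomorphism $V_pA\cong V_pB$ preserves the submodules $F_p(1)$. Hence the Kummer
classes satisfy $q_B=uq_A$ in $H^1(K,F_p(1))$ for some $u\in F_p^\times$. Taking
valuations gives
\[
u=\ord(q_B)/\ord(q_A)\in F^\times.
\]
The Kummer map $K^\times\otimes\QQ\to H^1(K,\QQ_p(1))$ is injective, and it stays
injective after applying $F\otimes_\QQ-$. So $q_B=uq_A$ holds in
$F\otimes K^\times$. After clearing denominators and killing torsion, we obtain an
$\cO$-linear isogeny between the two tori that carries the first lattice into the
second. It induces an isogeny $A^{\mathrm{an}}\to B^{\mathrm{an}}$, which is
algebraic by rigid GAGA.
\end{proof}

\begin{lemma} \label{lemm_open}
Let $\cA$ be a principally polarized $\cO$-surface over a $K$-variety $C$.
The set of $z\in C(K)$ such that $\cA_z$ is degenerate is open. So is the set of
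$z\in C(K)$ such that $\cA_z$ has good reduction.
\end{lemma}

\begin{proof}
Fix an odd prime $r\neq p$. For each $n$, the isomorphism class of the Galois module
$\cA_z[r^n]$ is locally constant in $z$, by Krasner's lemma. If $\cA_z$ is not
degenerate, inertia acts on its $r$-adic Tate module through a finite subgroup of
$\GL_4(\ZZ_r)$, and such a subgroup injects into $\GL_4(\FF_r)$. If $\cA_{z_0}$ is
degenerate, the image of inertia on $\cA_{z_0}[r^n]$ has order greater than
$|\GL_4(\FF_r)|$ for some $n$. This proves the first assertion.

Suppose that $\cA_{z_0}$ has good reduction. Over a finite unramified extension
$K'/K$, we can choose a full level-$r$ structure on $\cA_z$ that varies continuously
for $z$ near $z_0$. This gives a continuous map to the $K'$-points of the Siegel moduli
scheme of level $r$ over $\ZZ[1/r]$. The integral points of that scheme form an open
set containing the image of $z_0$. So the nearby fibres have good reduction over
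$K'$, and hence over $K$.
\end{proof}

\subsection{A complete family} \label{family}
Until the end of Section \ref{main}, the field $k$ is totally real and $S$ is a
nonempty finite set of finite places of $k$. Choose a prime $\ell\ge7$ that splits
completely in $k$ and lies below no place of $S$. Put
\[
\Sigma=S\cup\{v\mid\ell\}\cup\{v\mid\infty\}.
\]
There is a supersingular elliptic curve over $\FF_\ell$. By weak approximation on
Weierstrass coefficients, we can choose an elliptic curve $E/\QQ$ with good
supersingular reduction at $\ell$ and with $j(E)$ nonintegral at every place of $S$.
Let $A_0=E_k\otimes_\ZZ\cO$. This $\cO$-surface has good reduction above $\ell$ and
is degenerate at the places of $S$. The positive definite unimodular form
$(a,b)\mapsto\Tr_{F/\QQ}(ab/(\varepsilon\sqrt5))$ on $\cO$ gives it a principal
polarization.

\begin{proposition} \label{prop_curve}
There are a nice $k$-curve $C$, a principally polarized $\cO$-surface $\cA$ over $C$,
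and a finite closed subscheme $\cE\subset C$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item There is a point $c_0\in C(k)$ with $\cA_{c_0}\cong A_0$, and there is an
$\cO$-linear isomorphism $\cA[\ell]\cong A_0[\ell]\times_kC$.
\item Let $z,z'\in C(\ol k)$ with $z\notin\cE$. If $\cA_z\cong\cA_{z'}$ as
$\cO$-surfaces, then $z=z'$.
\item Let $\Omega\supseteq\ol k$ be an algebraically closed field and
$z\in C(\Omega)$. If $\cA_z$ is isogenous to an abelian variety defined over $\ol k$,
then $z\in C(\ol k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ be the fine moduli scheme over $k$ of principally polarized $\cO$-surfaces
$A$ with an $\cO$-linear isomorphism $A_0[\ell]\cong A[\ell]$. It is a twist of the
Hilbert modular surface of full level $\ell$, and is smooth of pure dimension two.
Its minimal compactification $M^*$ is projective over $k$, and $M^*\setminus M$ is
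finite \cite{Rap78,Cha90}. The surface $A_0$ defines a point $c_0\in M(k)$.

The finite group $\GL_2(\cO/\ell\cO)$ acts on $M_{\ol k}$ by changing the level
structure. We claim that two points of $M(\ol k)$ with isomorphic underlying
$\cO$-surfaces lie in one orbit. Indeed, the rational homology $H_1$ of a complex
$\cO$-surface has dimension two over $F$. So the alternating forms on it for which
$F$ is self-adjoint form an $F$-line. Two principal polarizations therefore differ by
a totally positive unit. This unit is a square, so the two polarized surfaces are
isomorphic, as claimed.

Embed $M^*$ in a projective space over $k$, and let $\Pi$ be the linear system of
quadrics through $c_0$. A general member of $\Pi$ avoids $M^*\setminus M$ and is
transversal to $M$ at $c_0$. By Bertini's theorem, it cuts out a smooth projective
curve contained in $M$.

Let $R\subset M_{\ol k}\times M_{\ol k}$ be the set of pairs of distinct points, both
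different from $c_0$, that lie in one orbit. It is locally closed of dimension at
most two. Three distinct points impose independent conditions on quadrics, so each
pair in $R$ imposes two conditions on $\Pi$. The incidence variety in $R\times\Pi$
thus has dimension at most $\dim\Pi$. It follows that a general member of $\Pi$
contains only finitely many pairs from $R$.

Choose a member defined over $k$ with all these properties, and let $C$ be the
connected component through $c_0$ of the curve it cuts out. This component is nice
because it has a rational point. Let $\cA$ be the restriction of the universal family.
Let $\cE\subset C$ be a finite closed subscheme containing the pairs from $R$ that lie
on $C$, and the points of $C$ in the orbit of $c_0$. Then (i) and (ii) hold.

Finally, extending scalars from $\ol k$ to $\Omega$ creates no new torsion points on
abelian varieties and no new homomorphisms between them. In the situation of (iii),
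the surface $\cA_z$ therefore descends to $\ol k$, together with its $\cO$-action,
polarization and level structure. So $z\in M(\ol k)$.
\end{proof}

We use the following form of Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB89}.
Let $V$ be a smooth geometrically integral $k$-variety, and let
$\Omega_v\subseteq V(k_v)$ be nonempty open subsets for $v\in\Sigma$. Then $V$ has a
closed point $P$ such that, for every $v\in\Sigma$, the scheme $P\times_kk_v$ is a
disjoint union of $k_v$-points lying in $\Omega_v$.

\begin{lemma} \label{lemm_g}
There are a finite morphism $g:C\to\PP^1_k$, of degree $d$ say, and open balls
$W_v\subset k_v$ around $0$ for $v\in\Sigma$, with the following property.
For $t\in W_v$, the fibre $g^{-1}(t)$ consists of $d$ distinct $k_v$-points, and each
of these points $z$ satisfies:
\begin{enumerate}[\upshape (i)]
\item if $v\in S$, then $z\notin\cE$ and $\cA_z$ is degenerate;
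\item if $v\mid\ell$, then $\cA_z$ has good reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
For finite $v\in\Sigma$, let $\Omega_v\subseteq C(k_v)$ be the set defined by (i) or
(ii). For real $v$, let $\Omega_v=C(k_v)$. By Lemma \ref{lemm_open}, each $\Omega_v$ is
open and contains a punctured neighbourhood of $c_0$.

Apply Moret-Bailly's theorem repeatedly, each time removing from $C$ the closed
points already found. We obtain a reduced effective divisor $D$, of degree greater
than twice the genus of $C$, which splits into points of $\Omega_v$ for every
$v\in\Sigma$. As $D$ is very ample, it is the divisor of zeros of a rational function
$g$. The fibre $g^{-1}(0)$ has the required properties. By the implicit function
theorem, so do the nearby fibres.
\end{proof}

\section{Rationality of local points} \label{rat}

We keep the notation of Subsection \ref{family}.

\begin{theorem} \label{thm_rational}
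Let $L\subset\ol k$ be a totally real finite extension of $k$ in which $\ell$ splits
completely, and let $T$ be a local system on $\Spec L$. Suppose that for every place
$w$ of $L$ we are given a point $z_w\in C(L_w)$ such that
\begin{enumerate}[\upshape (a)]
\item $T\cong T\cA_{z_w}$ as $\hO[\Gamma_w]$-modules, for every $w$;
\item $\cA_{z_w}$ has good reduction if $w\mid\ell$;
\item $z_w\notin\cE$ and $\cA_{z_w}$ is degenerate if $w$ lies above $S$.
\end{enumerate}
Then there is a point $z\in C(L)$ such that $z_w=z$ for every $w$ above $S$.
\end{theorem}

\subsection{Potential modularity}
We need three known results. The first is the case $n=2$ of \cite[Theorem C]{BLGGT14},
combined with the potential diagonalizability of Fontaine--Laffaille representations
\cite[Lemma 1.4.3]{BLGGT14}.

\begin{enumerate}[\upshape (M1)]
\item Let $L$ be a totally real field in which $\ell\ge7$ is unramified. Let
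$\rho:\Gamma_L\to\GL_2(\ol\QQ_\ell)$ be continuous and unramified almost everywhere,
with cyclotomic determinant, and crystalline with Hodge--Tate weights $\{0,1\}$ above
$\ell$. Suppose that its reduction is irreducible on $\Gamma_{L(\mu_\ell)}$.
Then there is a finite totally real extension $L'/L$ such that $\rho|_{\Gamma_{L'}}$ is
attached to a cuspidal Hilbert eigenform of parallel weight two.

\item Let $\rho$ be attached to such an eigenform over $L'$, and suppose that the image
of inertia is infinite at some place prime to $\ell$. Then $\rho$ occurs in
$V_\ell J\otimes\ol\QQ_\ell$ for an abelian variety $J$ over $L'$.
Indeed, by local-global compatibility \cite{Car86,Tay89}, the eigenform is special at
that place. By the Jacquet--Langlands correspondence, it transfers to a quaternion
algebra split at exactly one real place. One takes for $J$ the Jacobian of an
associated Shimura curve \cite{Car86}.

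\item (Faltings \cite{Fal83}.) For abelian varieties $A,B$ over a number field $K$ and
a prime number $r$, the module $V_rA$ is semisimple, and
$\Hom(A,B)\otimes\ZZ_r=\Hom_{\Gamma_K}(T_rA,T_rB)$.
\end{enumerate}

Recall also that if a number field $Z$ acts on an abelian variety up to isogeny, then
the rational $r$-adic Tate module is free over $Z\otimes\QQ_r$. At a place of good
reduction prime to $r$, the trace of Frobenius over $Z\otimes\QQ_r$ lies in $Z$ and is
independent of $r$; see \cite[Chapter II]{Rib76}.

Write $V_r=\bigoplus_{\lambda\mid r}V_\lambda$ for the representation
$T\otimes_{\hO}F_r$ of $\Gamma_L$.

\begin{lemma} \label{lemm_B}
Under the hypotheses of Theorem \ref{thm_rational}, there are a finite extension
$L'/L$ and an $\cO$-surface $B$ over $L'$ such that $V_rB\cong V_r$ as
$F_r[\Gamma_{L'}]$-modules for every prime number $r$.
\end{lemma}

\begin{proof}
The family $\cA\to C$ spreads out to an abelian scheme over a proper model of $C$,
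away from finitely many places. By the valuative criterion, $\cA_{z_w}$ has good
reduction for almost all $w$. Hence, by (a), each $V_\lambda$ is unramified almost
everywhere and has cyclotomic determinant. Its Frobenius traces lie in $F$ and are
independent of $\lambda$. The same holds over any finite extension of $L$.

Fix $\lambda\mid\ell$ and an embedding $F_\lambda\subset\ol\QQ_\ell$, and put
$\rho=V_\lambda\otimes_{F_\lambda}\ol\QQ_\ell$. By (b), it is crystalline with
Hodge--Tate weights $\{0,1\}$ above $\ell$. Let $w\mid\ell$, so that $L_w=\QQ_\ell$.
By (a) and Proposition \ref{prop_curve}(i), the reduction of $\rho|_{\Gamma_w}$ is
$E[\ell]\otimes\ol\FF_\ell$. As $E$ is supersingular at $\ell$, the image of
$\Gamma_{\QQ_\ell}$ in $\GL(E[\ell])$ is the normalizer of a nonsplit Cartan subgroup
\cite[Proposition 12]{Ser72}. The image of $\Gamma_{\QQ_\ell(\mu_\ell)}$ is its subgroup
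of determinant one. This subgroup is nonabelian, and its order $2(\ell+1)$ is prime to
$\ell$, so it acts absolutely irreducibly.

Thus (M1) applies and gives a field $L'$. Let $w'$ be a place of $L'$ above $S$.
By (c) and Lemma \ref{lemm_tate}(i), inertia at $w'$ has infinite image under $\rho$,
and $\rho|_{\Gamma_{L'}}$ is indecomposable. By (M2) and (M3), the representation
$\rho|_{\Gamma_{L'}}$ is irreducible and occurs in $V_\ell B\otimes\ol\QQ_\ell$ for some
$L'$-simple abelian variety $B$.

Let $D=\End_{L'}(B)\otimes\QQ$. This is a division algebra, of dimension $e^2$ over its
centre $Z$, say. By (M3),
\[
V_\ell B\otimes\ol\QQ_\ell\cong
\bigoplus_{\tau:Z\to\ol\QQ_\ell}\rho_\tau^{\oplus e},
\]
where the $\rho_\tau$ are irreducible, pairwise nonisomorphic and of equal dimension.
One of them, say $\rho_{\tau_0}$, is $\rho|_{\Gamma_{L'}}$. Therefore
$\dim B=e[Z:\QQ]$.

The variety $B$ does not have potentially good reduction at $w'$. So the toric part of
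its semistable reduction over a finite extension of $L'_{w'}$ is nontrivial. The
rational character group of this torus is a nonzero $D$-module of $\QQ$-dimension at
most $\dim B$. Hence $e^2[Z:\QQ]\le e[Z:\QQ]$, which gives $e=1$.

The Frobenius traces of $B$ over $Z$ generate the field $Z$, because the $\rho_\tau$ are
pairwise nonisomorphic. Their images under $\tau_0$ are traces of $\rho$, so
$\tau_0(Z)\subseteq F$. If $Z=\QQ$, replace $B$ by $B\otimes_\ZZ\cO$. Otherwise,
identify $Z$ with $F$ by $\tau_0$, and replace $B$ by an isogenous surface on which
$\cO$ acts. In both cases, for every prime $\mu$ of $F$, the representation $V_\mu B$ is
absolutely irreducible by (M3) and has the same Frobenius traces as $V_\mu$ at almost
all places of $L'$. The two are isomorphic by the theorems of Chebotarev and
Brauer--Nesbitt.
\end{proof}

\subsection{Proof of the rationality theorem}
\begin{proof}[Proof of Theorem \ref{thm_rational}]
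Call a point $z\in C(\ol k)$ \emph{adapted} if there is an $\hO$-linear isomorphism
$\varphi:T\cA_z\to T$ that is equivariant for some open subgroup $H\subseteq\Gamma_L$
fixing $z$. For $\sigma\in\Gamma_L$, the isomorphism
$\sigma\varphi\sigma^{-1}:T\cA_{\sigma z}\to T$ is then equivariant for
$\sigma H\sigma^{-1}$. So the set of adapted points is stable under $\Gamma_L$.

Let $w$ be a place above $S$, of residue characteristic $p$, and fix an $L$-embedding
$\ol k\hookrightarrow\ol{L_w}$. We first show that $z_w$ is algebraic and adapted.

Let $B$ be as in Lemma \ref{lemm_B}, and let $w'$ be the induced place of $L'$.
Inertia at $w'$ acts on $V_\ell B$ through an infinite group, so $B$ is degenerate at
$w'$. Moreover $V_pB\cong V_p\cong V_p\cA_{z_w}$ over $L'_{w'}$. By Lemma
\ref{lemm_tate}(ii), there is an $\cO$-linear isogeny $\cA_{z_w}\to B$ over $\ol{L_w}$.
By Proposition \ref{prop_curve}(iii), the point $z_w$ comes from a point
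$z\in C(\ol k)$.

The isogeny $\cA_z\to B$ is defined over a number field. Hence there are an open
subgroup $H\subseteq\Gamma_L$ and, for all prime numbers $r$, isomorphisms of
$F_r[H]$-modules
\[
\psi_r:V_r\cA_z\to V_r.
\]
The subgroup $H$ does not depend on $r$. On the other hand, (a) gives a
$\Gamma_w$-equivariant isomorphism $\varphi:T\cA_z\to T$. Let $\varphi_r$ be the induced
map $V_r\cA_z\to V_r$. The automorphism $\psi_r^{-1}\varphi_r$ commutes with
$H\cap\Gamma_w$, so it is a scalar in $F_r$ by Lemma \ref{lemm_tate}(i). Thus every
$\varphi_r$ is $H$-equivariant. So is $\varphi$, and $z$ is adapted.

Next we show that $z$ is the only adapted point. Let $z'$ be adapted. Shrink $H$ so
that it fixes $z'$ and $T\cA_z\cong T\cA_{z'}$ as $\hO[H]$-modules. By Lemma
\ref{lemm_tate}(i), the $\hO$-module
\[
\Hom_{\hO[H]}(T\cA_z,T\cA_{z'})
\]
is free of rank one, and its generators are the isomorphisms. By (M3), it equals
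$I\otimes_\cO\hO$, where $I$ is the module of $\cO$-linear homomorphisms
$\cA_z\to\cA_{z'}$ defined over $\ol k^H$. So $I$ is finitely generated and torsion-free
of rank one, and it is free because $\cO$ is principal. A generator of $I$ induces an
isomorphism of full Tate modules, and is therefore an isomorphism
$\cA_z\cong\cA_{z'}$. Since $z\notin\cE$, Proposition \ref{prop_curve}(ii) gives $z'=z$.

The unique adapted point is fixed by $\Gamma_L$ and does not depend on $w$. It is the
required point of $C(L)$.
\end{proof}

\section{Descent on orbifold models} \label{main}

We keep $k$, $S$, $\Sigma$ and $\cA\to C$ as in Subsection \ref{family}, and $g$, $d$,
$W_v$ as in Lemma \ref{lemm_g}.

\subsection{An orbifold model of projective space} \label{universal}
Let $N\ge2$. We identify $\PP^N=\Sym^N\PP^1$ with the space of nonzero polynomials of
degree at most $N$ in one variable, up to scalars.

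Let $\widetilde C$ be the normalization of $C$ in a Galois closure of $k(C)/k(\PP^1)$.
It is a smooth projective curve, possibly not geometrically connected. Let $\Delta$ be
the Galois group, and let $\Delta_1\subseteq\Delta$ be the subgroup with
$\widetilde C/\Delta_1=C$. The groups
\[
G=\Delta^N\rtimes\fS_N,\qquad
G_1=\Delta_1\times(\Delta^{N-1}\rtimes\fS_{N-1})\subset G
\]
act on the product $\widetilde C^N$ over $k$, with quotients $\PP^N$ and
$C\times\Sym^{N-1}\PP^1$. Put
\[
\cP=[\widetilde C^N/G],\qquad\cC=[\widetilde C^N/G_1].
\]
Then $\cC\to\cP$ is representable and finite \'etale of degree $Nd$. The first
projection induces a morphism $\phi:\cC\to C$.

Let $U\subset\PP^N$ be the open set of monic polynomials of degree $N$ with distinct
roots, none of which is a branch point of $g$. The group $G$ acts freely over $U$.
So $\cP$ is an orbifold model of $\PP^N$, isomorphic to it over $U$. For a field $K$ and
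$P\in U(K)$, the morphism $\phi$ induces an isomorphism
\begin{equation} \label{eq_fibre}
\cC\times_{\cP,P}\Spec K\xrightarrow{\ \sim\ }g^{-1}(\{P=0\})\subset C_K.
\end{equation}
For $v\in\Sigma$, let $W_v^{(N)}\subset U(k_v)$ be the set of monic polynomials of degree
$N$ with $N$ distinct roots in $W_v$. It is a nonempty open subset of $\PP^N(k_v)$.

\subsection{Embeddings with local conditions}

\begin{lemma} \label{lemm_embed}
Let $X$ be a nice $k$-variety and $N=2\dim X+2$. For each real place $v$, let
$K_v\subseteq U_v\subseteq X(k_v)$ with $K_v$ compact and $U_v$ open. There is a closed
immersion $h:X\to\PP^N$ such that
\begin{enumerate}[\upshape (i)]
\item $h(X(k_v))\subseteq W_v^{(N)}$ for every finite place $v\in\Sigma$;
\item for every real place $v$, one has $h(K_v)\subseteq W_v^{(N)}$, and the polynomial
$h(y)$ has a nonreal root for every $y\in X(k_v)\setminus U_v$;
\item $h(X)$ meets $U$, and $X\times_{\PP^N}\widetilde C^N$ is smooth.
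\end{enumerate}
\end{lemma}

\begin{proof}
Fix an embedding $X\subseteq\PP^a$, and consider the affine space of $(N+1)$-tuples of
forms of degree $e\ge1$ on $\PP^a$. Since $N>2\dim X$, the tuples that define a closed
immersion of $X$ contain a dense Zariski open subset.

Let $v\in\Sigma$. Consider the tuples over $k_v$ that have no common zero on $X(k_v)$
and satisfy the condition at $v$ in (i) or (ii). They form an open set for the $v$-adic
topology, because $X(k_v)$ is compact. We claim that this set is nonempty when $e$ is a
large multiple of $2(a+1)$. Choose $P_0\in W_v^{(N)}$.

If $v$ is finite, let $Q$ be a power, of degree $e$, of the norm form of a field
extension of $k_v$ of degree $a+1$. It has no zero on $\PP^a(k_v)$. Multiplying the
coefficients of $P_0$ by $Q$ gives a tuple that sends all of $X(k_v)$ to $P_0$.

If $v$ is real, let $P_1$ be a monic real polynomial of degree $N$ with a nonreal root.
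Choose a continuous function $\chi$ on $X(k_v)$ that equals $0$ on $K_v$ and $1$ outside
$U_v$. The map $(1-\chi)P_0+\chi P_1$ takes values in the monic polynomials and satisfies
(ii). The functions $f/(x_0^2+\dots+x_a^2)^j$, where $f$ is a form of degree $2j$, make up
an algebra that separates the points of $X(k_v)$. By the Stone--Weierstrass theorem, we
can approximate the coefficients of our map uniformly by such functions, with a common
denominator of any large even degree. This proves the claim.

Weak approximation now gives a closed immersion $h_0$ over $k$ satisfying (i) and (ii).
By Kleiman's transversality theorem in characteristic zero \cite[Theorem 2]{Kle74}, the
translate $\gamma h_0$ satisfies (iii) for all $\gamma$ in a dense Zariski open subset of
$\GL_{N+1}$. Choose such a $\gamma\in\GL_{N+1}(k)$ close to the identity at the places of
$\Sigma$, and put $h=\gamma h_0$.
\end{proof}

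\subsection{The Hasse principle and weak approximation}

\begin{proposition} \label{prop_main}
Let $X$, $K_v$ and $U_v$ be as in Lemma \ref{lemm_embed}. There is an orbifold model
$\pi:\cX\to X$ with the following property. Let $x\in\cX(\bfA_k)^{\fin}$ satisfy
$\pi(x_v)\in K_v$ for every real place $v$. Then there is a point $y\in X(k)$ such that
\[
y=\pi(x_v)\ \text{ for all }v\in S,\qquad y\in U_v\ \text{ for all real }v.
\]
\end{proposition}

\begin{proof}
Choose $h$ as in Lemma \ref{lemm_embed}, and put
\[
Y=X\times_{\PP^N}\widetilde C^N,\qquad\cX=[Y/G]=X\times_{\PP^N}\cP.
\]
In characteristic zero, taking $G$-invariants commutes with base change, so $Y/G=X$.
By Lemma \ref{lemm_embed}(iii), the stack $\cX$ is an orbifold model of $X$.

Let $x$ be as in the statement. We use the same letter for its image in
$\cP(\bfA_k)^{\fin}$. Apply Lemma \ref{lemm_global} to the cover $\cC\to\cP$ and the
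local system $\phi^*T\cA$. We obtain an \'etale $k$-algebra $L$ of degree $Nd$, a local
system $T$ on $\Spec L$, and for every place $v$ a morphism
\[
\zeta_v:\Spec(L\otimes_kk_v)\xrightarrow{\ \sim\ }x_v^*\cC\xrightarrow{\ \phi\ }C
\]
such that $\zeta_v^*T\cA$ is isomorphic to the pullback of $T$.

For $v\in\Sigma$, the point $P_v=h(\pi(x_v))$ is a monic polynomial in $W_v^{(N)}$.
By \eqref{eq_fibre}, the morphism $\zeta_v$ identifies $\Spec(L\otimes_kk_v)$ with
$g^{-1}(\{P_v=0\})$. By Lemma \ref{lemm_g}, this scheme consists of $Nd$ points defined
over $k_v$. Thus every place of $\Sigma$ splits completely in each field factor $L_i$ of
$L$. In particular, $L_i$ is totally real and $\ell$ splits completely in it.

For each place $w$ of $L_i$, lying above $v$, the morphism $\zeta_v$ gives a point
$z_w\in C(L_{i,w})$. These points satisfy hypothesis (a) of Theorem \ref{thm_rational} by
construction, and hypotheses (b) and (c) by Lemma \ref{lemm_g}. Applying that theorem to
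every $L_i$, we find a point $z\in C(L)$ whose base change to $k_v$ is $\zeta_v$ for all
$v\in S$.

Since $S$ is nonempty and $\infty\notin W_v$, the point $g(z)$ is given by an element
$t\in L$. Let $R$ be the characteristic polynomial of $t$ over $k$. For $v\in S$, exactly
$d$ points of $g^{-1}(\{P_v=0\})$ lie above each root of $P_v$. Hence
\[
R=P_v^{\,d}\qquad\text{for all }v\in S.
\]
In characteristic zero, a monic $d$-th root of a monic polynomial is unique and has its
coefficients in the same field. So all the $P_v$ with $v\in S$ equal one polynomial $P$
with coefficients in $k$. As $h$ is a closed immersion, we have $P=h(y)$ for a point
$y\in X(k)$, and $y=\pi(x_v)$ for all $v\in S$.

Finally, the roots of $P$ are conjugates of elements of the totally real fields $L_i$.
So $P$ has only real roots at every real place $v$ of $k$. By Lemma
\ref{lemm_embed}(ii), this forces $y\in U_v$.
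\end{proof}

\begin{theorem} \label{thm_hasse}
Let $X$ be a nice variety over a totally real number field $k$, and let $S$ be a nonempty
finite set of finite places. There is an orbifold model $\cX$ of $X$ such that the images
of $\cX(\bfA_k)^{\fin}$ and of $\cX(\bfA_k)^{\desc}$ in $\prod_{v\in S}X(k_v)$ both equal
the diagonal image of $X(k)$.
\end{theorem}

\begin{proof}
Take $K_v=U_v=X(k_v)$ in Proposition \ref{prop_main}. Then the image of
$\cX(\bfA_k)^{\fin}$ is contained in $X(k)$. The image of $\cX(\bfA_k)^{\desc}$ contains
$X(k)$ by Lemma \ref{lemm_surj} and \eqref{eq_chain}.
\end{proof}

\begin{theorem} \label{thm_weak}
Let $X$ be a nice variety over a totally real number field $k$. Then
$\ol{X(k)}=X(\bfA_k)^{\orb}$. The same holds with $\desc$ in place of $\fin$ in
\eqref{eq_orb}.
\end{theorem}

\begin{proof}
By Lemma \ref{lemm_surj} and \eqref{eq_chain}, both versions of $X(\bfA_k)^{\orb}$ contain
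$\ol{X(k)}$.

Let $a\in X(\bfA_k)\setminus\ol{X(k)}$. There are a nonempty finite set $S$ of finite
places, and open neighbourhoods $U_v$ of $a_v$ for $v\in S$ and for real $v$, such that no
rational point lies in all the $U_v$. For real $v$, choose a compact neighbourhood
$K_v\subseteq U_v$ of $a_v$. Let $\cX$ be the model given by Proposition \ref{prop_main}.
Then $\pi(\cX(\bfA_k)^{\fin})$ does not meet the neighbourhood
\[
\prod_{v\mid\infty}K_v\times\prod_{v\in S}U_v\times
\prod_{v\notin S,\ v\nmid\infty}X(k_v)
\]
of $a$. Hence $a\notin X(\bfA_k)^{\orb}$.
\end{proof}

\begin{remark}
The results have a consequence that does not mention stacks. For
$\sigma\in H^1(k,G)$, let $Y_\sigma\to\cX$ be the twist of the torsor $Y\to\cX$. The sets
$Y_\sigma(k)$ cover $X(k)$ by Lemma \ref{lemm_surj}, and $Y_\sigma(\bfA_k)^{\fin}$ maps to
$\cX(\bfA_k)^{\fin}$. Therefore, if $X(k)=\emptyset$, then $X$ has a single smooth
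branched Galois cover \emph{all} of whose twists have empty finite descent set.

For the threefolds of \cite{Poo10}, we get $X(\bfA_k)^{\desc}\neq\emptyset$ and
$\cX(\bfA_k)^{\desc}=\emptyset$, although $\cX\to X$ is birational and surjective on points
over every field.
\end{remark}

\begin{remark} \label{rk_limits}
The model in Theorem \ref{thm_hasse} depends on $S$, and we do not prove that the
components of $x\in\cX(\bfA_k)^{\fin}$ outside $S$ are rational. The stack structure is
essential to the argument. In particular, we do not prove Stoll's conjecture
\cite{Sto07} that finite descent on a curve itself suffices. Over a field with a complex
place, we do not know whether orbifold models of $X$ itself suffice; Corollary
\ref{cor_any} uses those of its Weil restriction.
\end{remark}

\section{Some consequences} \label{cons}

\subsection{Arbitrary number fields}

\begin{corollary} \label{cor_any}
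Let $X$ be a nice variety over any number field $k$, and let $R=\Res_{k/\QQ}X$. There is
an orbifold model $\cX$ of $R$ such that
\[
X(k)\neq\emptyset\iff\cX(\bfA_\QQ)^{\fin}\neq\emptyset.
\]
Under the identification $X(\bfA_k)=R(\bfA_\QQ)$, one has $\ol{X(k)}=R(\bfA_\QQ)^{\orb}$.
\end{corollary}

\begin{proof}
The $\QQ$-variety $R$ is nice. The identification is a homeomorphism carrying $X(k)$ onto
$R(\QQ)$. Apply Theorems \ref{thm_hasse} and \ref{thm_weak} to $R$.
\end{proof}

\subsection{Quotient stacks}
The next statement covers open varieties and the quotient stacks considered in \cite{LW}.

\begin{corollary}
Let $k$ be totally real, and let $S$ be a nonempty finite set of finite places. Let $\cY$
be the quotient stack of a smooth quasi-projective geometrically integral $k$-variety by
a linear $k$-group. There are a smooth separated Deligne--Mumford stack $\cZ$ of finite
type and a morphism $\cZ\to\cY$, surjective on $K$-points for every field $K\supseteq k$,
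such that $\cZ(\bfA_k)^{\fin}$ and $\cY(k)$ have the same image in
$\prod_{v\in S}\cY(k_v)$.
\end{corollary}

\begin{proof}
Embedding the group in some $\SL_n$ gives an $\SL_n$-torsor $V\to\cY$, where $V$ is a
smooth quasi-projective geometrically integral variety \cite[Section 2.3]{LW}. It is
surjective on $K$-points because $H^1(K,\SL_n)$ is trivial. Let $X$ be a nice
compactification of $V$, let $\cX$ be the model of Theorem \ref{thm_hasse}, and put
$\cZ=\cX\times_XV$. Surjectivity of $\cZ(K)\to\cY(K)$ follows from Lemma
\ref{lemm_surj}, and gives one inclusion.

Conversely, a point of $\cZ(\bfA_k)^{\fin}$ agrees at the places of $S$ with a point
$y\in X(k)$. This point lies in $V(k_v)$ for $v\in S$, hence in $V(k)$.
\end{proof}

\subsection{Decidability}

\begin{corollary} \label{cor_h10}
Suppose that there is an algorithm which, given a smooth projective $\QQ$-scheme $Y$ with
an action of a finite group $G$, decides whether $[Y/G](\bfA_\QQ)^{\desc}$ is empty. Then
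there is an algorithm which decides whether a given $\QQ$-variety has a rational point.
\end{corollary}

\begin{proof}
By Poonen \cite{Poo09}, an algorithm for nice varieties yields one for all varieties.
Take $k=\QQ$ and $S=\{2\}$. The curve $\widetilde C$ with its action, the morphism $g$ and
the balls $W_v$, taken with rational radii, are a finite amount of data independent of
the variety.

Given a nice variety $X$, enumerate tuples of forms over $\QQ$ until one defines a closed
immersion as in Lemma \ref{lemm_embed}, with $K_\infty=U_\infty=X(\mathbb R)$. The
geometric conditions can be tested by elimination theory. The local conditions can be
tested because the first-order theories of $\mathbb R$ and $\QQ_p$ are decidable. The
lemma guarantees that the search ends. We can then compute $Y$ and $G$, and
$X(\QQ)$ is empty if and only if $[Y/G](\bfA_\QQ)^{\desc}$ is.
\end{proof}

A negative solution of Hilbert's tenth problem over $\QQ$ is announced in \cite{Ope26}.
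Granting it, the descent obstruction on smooth proper Deligne--Mumford stacks over $\QQ$
is undecidable. None of the results above depends on that preprint.

\begin{thebibliography}{BLGGT14}

\bibitem[Alp21]{Alp21} L. Alp\"oge, \emph{Modularity and effective Mordell I},
arXiv:2109.07917.

\bibitem[BG21]{BG21} G. Baldi and G. Grossi, \emph{Finite descent obstruction for Hilbert
modular varieties}, Canad. Math. Bull. \textbf{64} (2021); arXiv:1910.12303.

\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor,
\emph{Potential automorphy and change of weight}, Ann. of Math. (2) \textbf{179} (2014),
501--609.

\bibitem[BL91]{BL91} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties},
Topology \textbf{30} (1991), 653--698.

\bibitem[BP22]{BP22} M. Bhargava and B. Poonen, \emph{The local-global principle for
integral points on stacky curves}, J. Algebraic Geom. \textbf{31} (2022), 773--782.

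\bibitem[BV24]{BV24} G. Bresciani and A. Vistoli, \emph{An arithmetic valuative criterion
for proper maps of tame algebraic stacks}, Manuscripta Math. \textbf{173} (2024).

\bibitem[Cao20]{Cao20} Y. Cao, \emph{Sous-groupe de Brauer invariant et obstruction de
descente it\'er\'ee}, Algebra Number Theory \textbf{14} (2020), 2151--2183.

\bibitem[Car86]{Car86} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{19} (1986), 409--468.

\bibitem[Cha90]{Cha90} C.-L. Chai, \emph{Arithmetic minimal compactification of the
Hilbert--Blumenthal moduli spaces}, Ann. of Math. (2) \textbf{131} (1990), 541--554.

\bibitem[CS20]{CS20} D. Corwin and T. M. Schlank, \emph{Brauer and \'etale homotopy
obstructions to rational points on open covers}, arXiv:2006.11699.

\bibitem[Dem09]{Dem09} C. Demarche, \emph{Obstruction de descente et obstruction de
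Brauer--Manin \'etale}, Algebra Number Theory \textbf{3} (2009), 237--254.

\bibitem[Dem26]{Dem26} J. L. Demeio, \emph{Ramified descent and transcendental
Brauer--Manin obstruction}, Algebra Number Theory \textbf{20} (2026), 419--443.

\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[HS12]{HS12} D. Harari and J. Stix, \emph{Descent obstruction and fundamental exact
sequence}, The arithmetic of fundamental groups (PIA 2010), Springer, 2012;
arXiv:1005.1302.

\bibitem[HS13]{HS13} Y. Harpaz and T. M. Schlank, \emph{Homotopy obstructions to rational
points}, Torsors, \'etale homotopy and applications to rational points, London Math. Soc.
Lecture Note Ser. 405, Cambridge Univ. Press, 2013, 280--413.

\bibitem[HV11]{HV11} D. Helm and J. F. Voloch, \emph{Finite descent obstruction on curves
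and modularity}, Bull. Lond. Math. Soc. \textbf{43} (2011), 805--810.

\bibitem[Kle74]{Kle74} S. L. Kleiman, \emph{The transversality of a general translate},
Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Lv26]{Lv26} C. Lv, \emph{Cohomological descent for obstructions to the local-global
principle}, arXiv:2603.23288.

\bibitem[LW23]{LW} C. Lv and H. Wu, \emph{The Brauer--Manin obstruction on algebraic
stacks}, arXiv preprint, June 2023.

\bibitem[LWZ26]{LWZ26} C. Lv, H. Wu and X. Zhang, \emph{Comparing local-global obstructions
on algebraic stacks}, arXiv:2608.02141.

\bibitem[MB89]{MB89} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 181--194.

\bibitem[Ope26]{Ope26} OpenAI, \emph{Hilbert's tenth problem over the rational numbers},
preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Poo09]{Poo09} B. Poonen, \emph{Existence of rational points on smooth projective
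varieties}, J. Eur. Math. Soc. \textbf{11} (2009), 529--543.

\bibitem[Poo10]{Poo10} B. Poonen, \emph{Insufficiency of the Brauer--Manin obstruction
applied to \'etale covers}, Ann. of Math. (2) \textbf{171} (2010), 2157--2169.

\bibitem[PVZ16]{PVZ16} S. Patrikis, J. F. Voloch and Yu. G. Zarhin, \emph{Anabelian geometry
and descent obstructions on moduli spaces}, Algebra Number Theory \textbf{10} (2016),
1191--1219.

\bibitem[Rap78]{Rap78} M. Rapoport, \emph{Compactifications de l'espace de modules de
Hilbert--Blumenthal}, Compositio Math. \textbf{36} (1978), 255--335.

\bibitem[Rib76]{Rib76} K. A. Ribet, \emph{Galois action on division points of abelian
varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976), 751--804.

\bibitem[San22]{San22} T. Santens, \emph{The Brauer--Manin obstruction for stacky curves},
arXiv preprint, 2022.

\bibitem[Sch09]{Sch09} T. M. Schlank, \emph{On the Brauer--Manin obstruction applied to
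ramified covers}, arXiv:0911.5728.

\bibitem[Ser68]{Ser68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic
curves}, W. A. Benjamin, 1968.

\bibitem[Ser72]{Ser72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre
fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem[Sko99]{Sko99} A. N. Skorobogatov, \emph{Beyond the Manin obstruction}, Invent.
Math. \textbf{135} (1999), 399--424.

\bibitem[Sko09]{Sko09} A. N. Skorobogatov, \emph{Descent obstruction is equivalent to
\'etale Brauer--Manin obstruction}, Math. Ann. \textbf{344} (2009), 501--510.

\bibitem[Ste26]{Ste26} B. Steklov, \emph{A $\mathrm{GL}_2$-characterization of the
birational section conjecture over $\mathbb Q$}, arXiv:2612.15698.

\bibitem[Sti15]{Sti15} J. Stix, \emph{On the birational section conjecture with local
conditions}, Invent. Math. \textbf{199} (2015), 239--265.

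\bibitem[Sto07]{Sto07} M. Stoll, \emph{Finite descent obstructions and rational points on
curves}, Algebra Number Theory \textbf{1} (2007), 349--391.

\bibitem[Tay89]{Tay89} R. Taylor, \emph{On Galois representations associated to Hilbert
modular forms}, Invent. Math. \textbf{98} (1989), 265--280.

\bibitem[Tay02]{Tay02} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur},
J. Inst. Math. Jussieu \textbf{1} (2002), 125--143.

\end{thebibliography}

\end{document}
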